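\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\def\BC{\mathbb C}\def\BP{\mathbb P}
\def\cA{\mathcal A}\def\cG{\mathcal G}\def\cI{\mathcal I}\def\cK{\mathcal K}
\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cU{\mathcal U}
\def\cX{\mathcal X}\def\cZ{\mathcal Z}
\def\FS{\mathfrak S}\def\ot{\otimes}\def\s{\sigma}\def\one{\mathbf 1}
\def\la{\lambda}\def\De{\Delta}\def\La#1{\Lambda^{#1}}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ld}{ld}\DeclareMathOperator{\Red}{Red}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On the ideals of fourth secant varieties of triple Segre products}
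\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the salmon conjecture in its ideal-theoretic form: the prime ideal of $\s_4(\BP^3\times\BP^3\times\BP^3)$ is minimally generated by the known equations of degrees $5$, $6$ and $9$. This gives generators for the ideal of $\s_4(\BP^a\times\BP^b\times\BP^c)$ for all $a,b,c$. The proof uses no computer calculation.
\end{abstract}

\maketitle

\section{Introduction}

Let $A,B,C$ be complex vector spaces, and let
$$\s_r=\s_r(\BP A^*\times\BP B^*\times\BP C^*)\subset\BP(A^*\ot B^*\ot C^*)$$
be the $r$-th secant variety of the Segre variety, the closure of the set of sums of $r$ decomposable tensors. Polynomials vanishing on $\s_r$ certify lower bounds for the complexity of bilinear maps. For $r=4$ they are also the basic invariants of the general Markov model of DNA evolution \cite{AR}.

Generators of the ideal of $\s_2$ were found by Landsberg and Manivel \cite{LM1}, and for any number of factors by Raicu \cite{Raicu}. Landsberg and Weyman \cite{LW} found generators for $\s_3$, and for all $\s_r$ when one factor is $\BP^1$. They also reduced the problem for $\s_r$ to the {\it basic case} in which $A,B,C$ have dimension $r$. The basic case for $r=4$ is Allman's salmon problem. Three families of equations are known.

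\begin{definition}
Let $M_5,M_6,M_9$ be the following modules in the ideal of $\s_4$:
\begin{align*}
M_5&=S_{2111}A\ot S_{2111}B\ot S_{311}C\ \text{ and its two permutations},\\
M_6&=S_{3111}A\ot S_{222}B\ot S_{222}C\ \text{ and its two permutations},\\
M_9&=S_{333}A\ot S_{333}B\ot S_{333}C.
\end{align*}
The modules $M_5$ and $M_9$ come from Strassen's commutation conditions \cite{Strassen,LM2}, and $M_6$ was found in \cite{LM1}.
\end{definition}

The {\it salmon conjecture} (see \cite{BO}) asserts that these modules generate the ideal in the basic case. They define $\s_4$ as a set, by work of Friedland \cite{Fr}, Bates and Oeding \cite{BO}, and Friedland and Gross \cite{FG}. Following numerical work of Daleo and Hauenstein \cite{DH}, Oeding \cite{Oed} determined the ideal of $\s_4(\BP^2\times\BP^2\times\BP^n)$ by a Macaulay2 calculation. Jagie\l\l a and Jelisiejew \cite{JJ2} recently constructed a partial desingularization of $\s_r$, the {\it concise secant variety}. They used it to show that the normalization of $\s_4(\BP^3\times\BP^3\times\BP^3)$ is arithmetically Gorenstein, and suggested that it might lead to the ideal. It is the starting point of this paper.

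\subsection*{Notation}
$S_\la A$ is the irreducible $GL(A)$-module of highest weight $\la$, and $[\la]$ is the corresponding module for the symmetric group. We say that $S_\la A\ot S_\mu B\ot S_\nu C$ has {\it type} $(\la,\mu,\nu)$. For a graded module or complex $L$ over a polynomial ring, $\Tor_i(L)$ means $\Tor_i(L,\BC)$. Line bundles are written additively. Except in Theorem \ref{general} and Lemma \ref{trunc}, the spaces $A,B,C$ have dimension four. We put $S=\Sym(A\ot B\ot C)$, write $I\subset S$ for the ideal of $\s_4$, and write $N$ for the normalization of $S/I$.

\smallskip

We prove the conjecture in full.

\begin{theorem}\label{main}
The ideal of $\s_4(\BP^3\times\BP^3\times\BP^3)$ is minimally generated by $M_5$, $M_6$ and $M_9$, that is, by $1728$ quintics, $3000$ sextics and $8000$ polynomials of degree nine.
\end{theorem}

\begin{theorem}\label{general}
For $A,B,C$ of any dimensions, the ideal of $\s_4(\BP A^*\times\BP B^*\times\BP C^*)$ is generated by $M_5$, $M_6$, $M_9$ and the $5\times5$ minors of the three flattenings.
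\end{theorem}

One step of the proof is the equality $N=S/I$ (Proposition \ref{normal}). Its analogue fails in every basic case with $r\ge5$ \cite{BI}.

\subsection*{Overview}
After the preliminaries in \S\ref{review}, we study in \S\ref{cover} the concise secant variety of $3\times3\times3$ tensors with its four summands ordered. It is terminal, its canonical class is trivial, and its divisors of log discrepancy two can be listed. In \S\ref{vanishing} we use the minimal model program to turn this list into a numerical criterion for the vanishing of $H^1$. In \S\ref{kernels} we apply the criterion to the kernel bundles that control the generators and relations of $N$. This suffices for almost all types in which two of the three partitions have fourth part at least two. For the other types we need five modules supported on $\s_4(\BP^3\times\BP^2\times\BP^2)$, which we compute in \S\ref{case433}. The theorems are proved in \S\ref{case444}.

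\section{Review of syzygies, discrepancies and concise tensors}\label{review}

\subsection{Syzygies}
We use the geometric method \cite[Chapter 5]{Weyman} in the following form. Let $P$ be a smooth projective variety and $E$ a vector space. Let $\xi\to E\ot\cO_P$ be a map of vector bundles whose zero scheme $Y\subset P\times E^*$ has codimension equal to the rank of $\xi$. For a vector bundle $L$ on $P$, the Koszul complex gives, over $\Sym E$,
\begin{equation}\label{geom}
\Tor_i(R\Gamma(Y,L))_j=H^{j-i}(P,\La j\xi\ot L).
\end{equation}
If this vanishes for $i<0$, then $L$ has no higher cohomology on $Y$.

\begin{lemma}\label{trunc}
Let $\dim A=n$, and let $\theta$ be a highest weight with $\theta_{n-1}\ge\theta_n+2$. Let $L\subset S_\theta A\ot\Sym(A\ot E)$ be the submodule formed by the types whose $n$-th part exceeds $\theta_n$. Then $\Tor_0(L)=S_{\theta+e_n}A\ot E$ and $\Tor_1(L)=S_{\theta+2e_n}A\ot\La2E$.
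\end{lemma}

\begin{proof}
On the space of lines $\ell\subset A$, apply \eqref{geom} to $\xi=\ell\ot E$ and the bundle $S_{\theta_1,\dots,\theta_{n-1}}(A/\ell)\ot\ell^{\theta_n}$. By Bott's theorem we get a module all of whose types have $n$-th part $\theta_n$, and with $\Tor_i=S_{\theta+ie_n}A\ot\La iE$ for $i\le2$. Its first syzygy module is therefore $L$.
\end{proof}

\subsection{Discrepancies}
We follow \cite{KM}, and write $\ld$ for log discrepancy. Let $\BC^*$ act with nonnegative weights on an affine pair $(Y,D)$. Let $\tilde Y$ be the weighted blow-up of the fixed locus, with exceptional divisor $E$. For a divisor $F$ over $Y$,
\begin{equation}\label{weighted}
\ld(F;Y,D)=\ld(F;\tilde Y,\tilde D+E)+\ld(E;Y,D)\,\ord_FE.
\end{equation}
Up to finite quotients, $\tilde Y$ is locally a line bundle with zero section $E$. So if $(Y,D)$ is log canonical (resp.\ klt) off the fixed locus, then $(\tilde Y,\tilde D+E)$ is log canonical (resp.\ plt).

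\subsection{Concise tensors}\label{concise}
A tensor is {\it concise} if its three flattenings are injective. Let $\cM$ be the quotient stack, by $GL_4^3$, of the variety of concise $4\times4\times4$ tensors of border rank four. It carries bundles $U,V,W$ of rank four and a tensor $\tau\in U\ot V\ot W$.

Up to permutation of the factors, $\cM$ has eleven points \cite{JJ1}. Nine are multiplication tensors of algebras. These are the five {\it curvilinear} algebras $\BC[s]/(p)$ and
\begin{align*}
&\mathrm{I}:\ \BC\times\BC[x,y]/(x,y)^2, &&\mathrm{II}:\ \BC[x,y]/(x^2,y^2),\\
&\mathrm{II}':\ \BC[x,y]/(x^2,xy,y^3), &&\mathrm{IV}:\ \BC[x,y,z]/(x,y,z)^2.
\end{align*}
The other two are spaces of matrices $\BC\cdot\mathrm{Id}\oplus\mathfrak a$, where $K\subset\BC^4$ has dimension two and $\mathfrak a$ is a hyperplane in $\Hom(\BC^4/K,K)$. We call this class III if the equation of $\mathfrak a$ has rank two, and class $\mathrm{III}'$ if it has rank one.

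Each of these tensors has an invertible slice. So $\cM$ has three smooth charts given by the closure $\Red$ of the set of Cartan subalgebras in the Grassmannian of $\mathfrak{sl}_4$. This variety is normal of dimension $12$. It is smooth outside class IV, where a normal slice is the cone over $G(2,6)$, with structure constants of the algebra as coordinates \cite{IM,JJ2}. The charts give a rank four sheaf of commutative algebras $\cA$ on $\cM$ acting on $U^*,V^*,W^*$. We call a factor {\it cyclic} at a point if the corresponding module is free there. The number of cyclic factors is two in class I, three in class II, and one in class III.

The curvilinear locus $\cM^\circ$ has complement of codimension four. It has a smooth chart given by the monic quartics $p=\prod(s-s_i)$, with
\begin{equation}\label{chart}
U^*=V^*=W^*=\cA=\cO[s]/(p),\qquad\tau(f,g,h)=\sum_if(s_i)g(s_i)h(s_i)/p'(s_i).
\end{equation}
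A superscript $\circ$ will always denote the preimage of $\cM^\circ$.

Let $\cZ_{d,e,f}$ be the total space of $\Hom(U,\BC^d)\oplus\Hom(V,\BC^e)\oplus\Hom(W,\BC^f)$ over $\cM$. The image of $\tau$ is a tensor $T\in\BC^d\ot\BC^e\ot\BC^f$. The concise secant variety of \cite{JJ2} is the open substack on which $U^*\to\BC^e\ot\BC^f$ and $V^*\to U\ot\BC^f$ are injective. Together with $W^*\subset U\ot V$, these inclusions embed it as a closed subvariety of a tower of three Grassmann bundles over $\BC^d\ot\BC^e\ot\BC^f$. For $d=e=f=4$ it is birational to the cone over $\s_4$. Since $\cZ_{4,4,4}$ is normal, its ring of functions is $N$. For dominant weights $\la,\mu,\nu\in\mathbb Z^4$ put
$$S_{\la\mu\nu}=S_\la U\ot S_\mu V\ot S_\nu W,\qquad N_{\la\mu\nu}=\Gamma(\cM,S_{\la\mu\nu}).$$
Then $N=\bigoplus N_{\la\mu\nu}\ot S_\la A\ot S_\mu B\ot S_\nu C$, where the sum is over partitions.

\section{Ordering the four summands}\label{cover}

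Let $\pi:X\to\cM$ be the normalization of $\cM$ in the $\FS_4$-cover that orders the four summands of a general $\tau$. On $X$ there are four characters $x\mapsto x_i$ of $\cA$. Let $\De_{ij}$ be the divisor where the $i$-th and $j$-th agree. The sum $\delta=\sum\De_{ij}$ is cut out by the determinant of $\cA\to\cO^4$, and $2\delta=\pi^*\De$, where $\De$ is the discriminant.

On $X^\circ$, with coordinates $s_i$ as in \eqref{chart}, evaluation at $s_i$ gives vectors $u_i,v_i,w_i$ spanning line subbundles of $U,V,W$. Let $a_i,b_i,c_i$ be the duals of these line bundles, and let $h_A,h_B,h_C$ be the determinants of $U,V,W$. By \eqref{chart} and Vandermonde's formula,
\begin{equation}\label{classes}
a_i+b_i+c_i=\sum_{j\ne i}\De_{ij},\qquad h_A+h_B+h_C=\delta,\qquad\sum_ia_i=h_B+h_C.
\end{equation}
Here and below, a statement about one factor applies to all three.

\begin{lemma}\label{cones}
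At a point of class {\rm I}, {\rm II} or {\rm III}, a normal slice in $X$ is the cone over the Segre variety $E=(\BP^1)^k$, with $k=3,3,4$ respectively. It is curvilinear off the vertex. Let $J\subset\{1,2,3,4\}$ be the set of characters that collide. On the blow-up of the vertex, $\cO(-E)|_E$ has degree $\one=(1,\dots,1)$, and the following hold.
\begin{enumerate}
\item In classes {\rm I} and {\rm III} the factors of $E$ are indexed by $J$, and the strict transform of $\De_{ij}$ has degree $e_i+e_j$ for $i,j\in J$. In class {\rm II} they are indexed by $12|34$, $13|24$, $14|23$, and $\De_{ij}$ has degree $\one-e_{ij|kl}$.
\item For distinct $i,j\in J$, the minimal order of $x_i-x_j$ along $E$, for $x\in\cA$, is one.
\item The line spanned by $u_i$ extends over $E$. It is constant on $E$ if $U^*$ is cyclic or $i\notin J$. Otherwise it is the $i$-th projection followed by a linear embedding of $\BP^1$, the same for all $i$.
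\end{enumerate}
\end{lemma}

\begin{proof}
If $U^*$ is cyclic then $u_i$ is the $i$-th character, so (3) is clear. In each model below, the local factor of $\cA$ is generated by elements whose eigenvalues have weight one, which gives (2).

In class I the slice in $\cM$ is the space of binary cubics, which parametrizes algebras of rank three. The roots $\rho_i$ of the cubic span the traceless parts of the idempotents. Ordering them gives the cone over $(\BP^1)^3$. In the non-cyclic factor, $u_i$ spans the line of the idempotent. It equals $\rho_i$ minus a scalar of weight one, which proves (3).

In class II the slice is $x^2=2\alpha y+\beta$, $y^2=2\alpha'x+\beta'$. Write $x=\sum p_k\chi_k$ and $y=\sum q_k\chi_k$, where $\chi_1,\chi_2,\chi_3$ are the nontrivial characters of the Klein group, viewed as functions on the four points. The equations become
$$p_ip_j=\alpha q_k,\qquad q_iq_j=\alpha'p_k,\qquad p_kq_k=\alpha\alpha'\qquad(\{i,j,k\}=\{1,2,3\}).$$
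They define the cone over $(\BP^1)^3$. The divisor $\De_{12}$ is $p_2+p_3=q_2+q_3=0$, of degree $(0,1,1)$.

The subalgebras of classes III and $\mathrm{III}'$ form a smooth $7$-fold in $\Red$. Split $\BC^4=K\oplus K'$. A nearby subalgebra consists of matrices $\left(\begin{smallmatrix}\alpha(x)&x\\ \beta(x)&\alpha'(x)\end{smallmatrix}\right)$, with $x$ in a hyperplane. The torus scaling $K$ gives weight one to $\alpha,\alpha'$ and weight two to $\beta$. In class III the slice is a five-dimensional representation of $SL(K)\times\BC^*$ with positive weights. For a basis $x,y,z$ of the subalgebra, consider the binary quartic $f\mapsto\det(f,fx,fy,fz)$ on $K^*$. It has weight one, so it is a linear function on the slice. At a Cartan subalgebra it is a nonzero multiple of the product of the $K$-components of the four eigenvectors. These components never vanish, since a hyperplane in $\Hom(K',K)$ has no common kernel. So the quartic identifies the slice with the irreducible module $S^4K$, and ordering its roots gives the cone over $(\BP^1)^4$. The $K'$-components of the eigenvectors have weight one, which proves (3). The dual module is treated in the same way.
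\end{proof}

Put $\cX=\cZ_{3,3,3}\times_\cM X$, and let $\bar u_i,\bar v_i,\bar w_i\in\BC^3$ be the images of $u_i,v_i,w_i$. Let $Z\subset\cX$ be the preimage of the concise secant variety. It is a normal variety, smooth over $X$ and projective over $\BC^3\ot\BC^3\ot\BC^3$. The blow-ups in Lemma \ref{cones} define divisors over $Z$, which we call {\it special}.

\begin{proposition}\label{terminal}
The variety $Z$ is terminal and $K_Z\sim0$. A divisor over $Z$ of log discrepancy two is either special, or is obtained by blowing up a codimension two subvariety of the smooth variety $Z^\circ$.
\end{proposition}

\begin{proof}
Outside $\delta$ and a subset of codimension three, $Z$ is open in the fourth power of the punctured cone over $(\BP^2)^3$. This cone has a nowhere vanishing volume form $t^2\,dt\,dz_1\cdots dz_6$, where the $z_k$ are affine coordinates on $(\BP^2)^3$ and $t$ is the corner entry of the tensor. Let $(t,z)$ and $(t',z')$ be the first two summands, and put $\epsilon=z_1'-z_1$. By \eqref{chart}, local coordinates at a general point of $\De_{12}$ are
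$$z,\quad\epsilon,\quad(z_k'-z_k)/\epsilon\ \ (2\le k\le6),\quad\epsilon t,\quad t+t',$$
together with the other two summands. The product of the four volume forms thus has order $-4-1+5=0$ along $\De_{12}$. Hence $K_Z\sim0$.

We claim that $(\cM,\frac34\De)$ is log canonical. At two double points $\De$ has normal crossings. For the other singular algebras, give the generators degree one, except that $\deg x=2$ in class $\mathrm{II}'$. This defines a weighted blow-up of the slice. Let $d$ be its log discrepancy, and let $w$ be the weight of $\delta$, which is the sum of the degrees of a basis of the algebra.
$$
\begin{array}{c|cccccccc}
&s^2&s^3&s^4&\mathrm I&\mathrm{II}&\mathrm{II}'&\mathrm{III},\mathrm{III}'&\mathrm{IV}\\ \hline
\text{positive weights}&2&2,3&2,3,4&1^4&1^2,2^2&1^2,2^3&1^5&\text{all }1\\
d&2&5&9&4&6&8&5&6\\
w&1&3&6&2&4&5&3&3
\end{array}
$$
In class $\mathrm{II}'$ the weights are the tangent weights $1^4,2^4$ of the Hilbert scheme of the plane, less those of $\partial_x,\partial_y,y\partial_x$. In class $\mathrm{III}'$ the normal weights of the $7$-fold agree with those in class III by continuity. In class IV, $d$ is the index of $G(2,6)$. In every column $d\ge\frac32w$. The claim follows from \eqref{weighted} by induction on the codimension.

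Since $K_X=\pi^*(K_\cM+\frac12\De)$, the pair $(Z,\frac12\delta)$ is log canonical. As $Z$ is smooth off $\delta$, it is klt. Let $F$ be an exceptional divisor over $Z$, and consider the class of the generic point of its center.

In the curvilinear case $Z$ is smooth there and the assertion is standard. In classes I, II, III and $\mathrm{III}'$, formula \eqref{weighted} gives $\ld(F)\ge2\ord_FE\ge2$, with equality only when $F=E$ is special. In class IV it gives $\ld(F)\ge d-w=3$.

In class $\mathrm{II}'$ we have $d>\frac32w$, so $\ld(F)>\frac12\ord_F\delta$. Let $(R,\mathfrak m)$ be the valuation ring of $F$. Then $\ord_F\delta$ is the colength of $\cA\ot R$ in $R^4$. This subring is local, so it lies in $R\cdot1+\mathfrak mR^4$, which has colength three. The inclusion is strict, because the closed fiber of the larger ring is of class IV. So $\ord_F\delta\ge4$ and $\ld(F)>2$.
\end{proof}

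\section{A vanishing theorem}\label{vanishing}

The {\it degree} of an effective divisor on $Z$ at a special divisor is the multidegree of its strict transform on a general fiber $(\BP^1)^k$. Bigness is understood relative to $\BC^3\ot\BC^3\ot\BC^3$.

\begin{proposition}\label{criterion}
Let $D$ be a big Weil divisor on $Z$ whose stable base locus contains no divisor. Assume:
\begin{enumerate}
\item[(a)] along each codimension two subvariety of $Z^\circ$, some member of $|D|$ has multiplicity at most one;
\item[(b)] at each special divisor, some member of $|D|$ has a degree whose smallest entry is at most one.
\end{enumerate}
Then $H^1(Z,\cO(D))=0$. If moreover
\begin{enumerate}
\item[(c)] the two smallest entries of each of these degrees differ by at most one,
\end{enumerate}
then $H^1(Z^\circ,\cO(D))=0$.
\end{proposition}

\begin{proof}
Let $Z'$ be a $\mathbb Q$-factorial small modification of $Z$. It has trivial canonical class and the same discrepancies as $Z$, so it is terminal and smooth in codimension two. The sheaf $\cO_{Z'}(D)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}. Let $R\subset Z'$ be closed of codimension at least two. By local cohomology, $H^1(Z',D)$ injects into $H^1(Z'\setminus R,D)$. A class on $Z'\setminus R$ extends to $Z'$ if it vanishes on the punctured spectrum at each generic point of $R$ of codimension two.

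By \cite{BCHM} there is a small $\mathbb Q$-factorialization $Z_0\to Z$ on which $D$ is nef, and hence semiample, over $Z$. It is an isomorphism over $Z^\circ$, and $H^1(Z,D)\subset H^1(Z_0,D)$. We claim:
\begin{equation}\label{loss}
\text{if $\ld(F)=2$, then some $D'\in|D|$ has $\ord_FD'\le1$ on $Z_0$.}
\end{equation}
If $F$ is not special, this is (a), by Proposition \ref{terminal}. If $F$ is special, take $D'$ as in (b). By semiampleness there is a divisor $D''=D'+\frac1t\operatorname{div}f$ which is effective over a neighborhood of the generic point of the center of $F$ on $Z$, and has $\ord_FD''=0$. Then
$$0\le\deg D''=\deg D'+\tfrac1t(\ord_Ff)\one=\deg D'-(\ord_FD')\one,$$
which proves \eqref{loss}.

Now run a $D$-minimal model program with scaling \cite{BCHM}. Since $D$ has no stable fixed divisor, it consists of flips $Z_i\dashrightarrow Z_{i+1}$. It ends with $D$ nef and big, and there $H^1(D)=0$ by the Kawamata--Viehweg theorem. To see that $H^1(Z_0,D)=0$, it suffices to show that each class in $H^1(Z_i,D)$ extends to $Z_{i+1}$.

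Let $p,q$ be the maps from a common resolution to $Z_i,Z_{i+1}$. Then $p^*D=q^*D+G$, where $G$ is effective and exceptional, and $-G$ is $q$-nef. Localize at a codimension two generic point of the flipped locus. There $q$ is a sequence of point blow-ups of a regular surface. If $F_1,F_2,\dots$ are the total transforms of the exceptional curves, then $K_q=\sum F_j$ and $G=\sum m_jF_j$. The order of an effective divisor along a valuation does not increase under the flips and stays nonnegative. So \eqref{loss} gives $m_1\le1$. Nefness of $-G$ gives $m_j\le m_1$. Hence $G\le K_q$. The pullback of our class therefore maps to $R^1q_*(q^*D+K_q)=0$, and so the class vanishes on the punctured spectrum. This proves the first assertion.

For the second, we extend a class on $Z^\circ$ to $Z_0$. Blowing up a codimension two component of $Z_0\setminus Z^\circ$ gives a divisor of log discrepancy two. So the component lies over the generic point $\zeta$ of the center of a special divisor $E$. By (c) and the K\"unneth formula, $H^1((\BP^1)^k,\cO(\deg D'+t\one))=0$ for all $t\in\mathbb Z$. Filtering by the order of pole along $E$, we find that $H^1(\cO(D))$ vanishes on the punctured spectrum at $\zeta$. Hence the class extends.
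\end{proof}

We apply the criterion to sums of the following linear systems on $\cX$, each denoted by its class. The system $a_i$ is given by the coordinates of $\bar u_i$. The system $a_{ij}=a_i+a_j-\De_{ij}$ is given by the coordinates of $\bar u_i\wedge\bar u_j$, with $\De_{ij}$ removed. The system $h_A$ is given by the maximal minors of $U^*\to\BC^3\ot\BC^3$. Finally, on $X^\circ$ let $U^+\subset V\ot W$ be the rank five subbundle spanned by $U^*$ and $v_i\ot(w_j-w_i)/(s_j-s_i)$. The maximal minors of $U^+\to\BC^3\ot\BC^3$ give the system
$$k^A_{ij}=b_i+c_j-\De_{ij}+h_A.$$
Similarly $k^B_{ij}=a_i+c_j-\De_{ij}+h_B$.

\begin{lemma}\label{systems}
\begin{enumerate}
\item On $\cX^\circ$ the base loci of $a_i$ and $h_A$ have codimension at least three. The base locus $F^A_{ij}$ of $a_{ij}$ is irreducible of codimension two and dominates $X$. That of $k^A_{ij}$ is $F^B_{ij}\cup F^C_{ij}$ up to codimension three. General members have multiplicity one along these loci.
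\item At a special divisor, general members have the following degrees. The system $h_A$ has degree $0$. The system $a_i$ has degree $e_i$ if $i\in J$ and $U^*$ is not cyclic, and degree $0$ otherwise. Moreover
$$\deg a_{ij}=\deg(a_i+a_j)-\deg\De_{ij}+o\one,\qquad\deg k^A_{ij}=\deg(b_i+c_j)-\deg\De_{ij}+o'\one.$$
Here $o=1$ if $i,j\in J$ and $U^*$ is cyclic. Also $o'=1$ if $i,j\in J$, unless the class is {\rm III} and $U^*$ is cyclic. In all other cases these numbers are zero.
\item The class $a_i$ is big, and $2\De_{ij}$ is equivalent to an effective divisor not containing $\De_{ij}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L\subset\BC^4\ot\BC^4$ be a subspace, and let $r_k$ be the dimension of the locus of rank $k$ matrices in $\BP L$. Projection from $(v,w)\in\BP^3\times\BP^3$ fails to be injective on $L$ exactly when $L$ meets $v\ot\BC^4+\BC^4\ot w$. Such pairs $(v,w)$ form a set of dimension at most $\max(r_1+3,r_2+1)$.

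(1) At a curvilinear point, $U^*$ has $r_1=0$ and $r_2\le1$. So the bad pairs have codimension at least three for $U^*$, and at least two for $U^+$. The non-surjective maps $V\to\BC^3$ form an irreducible locus of codimension two. It is not in the base locus of $h_A$, because four general points of $\BP^1\times\BP^2$ are independent. The assertions on $a_i$ and $a_{ij}$ concern generic $3\times1$ and $3\times2$ matrices.

It remains to treat $k^A_{12}$, and by the above we may work off $\delta$. Outside $F^B_{12}\cup F^C_{12}$, the tensors $\bar v_1\ot\bar w_1$, $\bar v_1\ot\bar w_2$, $\bar v_2\ot\bar w_2$ span a hyperplane in $\langle\bar v_1,\bar v_2\rangle\ot\langle\bar w_1,\bar w_2\rangle$. It is three conditions for $\bar v_3\ot\bar w_3$ to lie in this hyperplane, and likewise for $\bar v_4\ot\bar w_4$. A relation involving both forces $\bar w_3\wedge\bar w_4=0$ or $\bar v_3,\bar v_4\in\langle\bar v_1,\bar v_2\rangle$, and also the same alternative with $v,w$ exchanged. This has codimension at least three. At a general point of $F^B_{12}$, a first order motion of $\bar v_1$ restores independence, so the multiplicity is one.

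(2) The degrees of $a_i$ and $a_{ij}$ follow from Lemma \ref{cones}, with $o$ the order of $u_i\wedge u_j$ along $E$. In classes I, II and III the space $U^*$ has $r_1\le1$. So a general projection is injective on any given five-dimensional space containing $U^*$. Thus $h_A$ has degree zero, and $o'$ is the order along $E$ of $v_i\ot w_j$ modulo $U^*$. The form $xf\ot g-f\ot xg$ kills $U^*$ and takes the value $(x_i-x_j)f(v_i)g(w_j)$. So $o'\le1$, and $o'=0$ unless $i,j\in J$. In class III with $U^*$ cyclic, $v_i\ot w_j\notin\mathfrak a$ at a general point of $E$, so $o'=0$. In the remaining cases $o'=0$ would give a degree with a negative entry.

(3) For general data, $T$ modulo $\bar u_1$ is a pencil of $3\times3$ matrices with distinct eigenvalues. It determines the lines $\bar v_j\ot\bar w_j$ for $j\ge2$, and $T$ then determines the whole decomposition. So $(T,[\bar u_1])$ is birational onto its image, and $a_1$ is big. The determinants of $\bar u_i,\bar u_j,\bar u_k$ give divisors of class $a_i+a_j+a_k-\De_{ij}-\De_{ik}-\De_{jk}$ containing no component of $\delta$. By \eqref{classes}, their sum over the three factors and the triples $124$, $234$ is $2\De_{13}-2\De_{24}$.
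\end{proof}

Define eleven classes, writing sums as words:
\begin{align*}
D_0&=b_1c_2a_{12}a_3a_4,&D_1&=b_1c_2a_{12}a_3a_4k^A_{12},&D_2&=a_{12}b_{12}c_{12}a_3a_4,\\
D_3&=b_1b_1c_2c_3a_4b_4c_4,&D_4&=b_{12}c_{23}a_4b_4c_4,&D_5&=b_1c_2b_3c_4,\\
D_6&=b_1b_1c_2c_3c_4,&D_7&=b_{12}c_{13}c_{24}c_3c_4,&D_8&=b_{12}c_{13}c_3\De_{24},\\
D_9&=b_{12}c_{12}c_4\De_{13},&D_{10}&=b_{12}b_1k^B_{14}.
\end{align*}

\begin{proposition}\label{eleven}
Let $l,m,n\ge0$, and let $\la,\mu,\nu$ be partitions. For $t\ne1$,
$$H^1(\cX^\circ,D_t+lh_A+mh_B+nh_C)=0,\qquad H^1(X^\circ,\cO(D_t)\ot S_{\la\mu\nu})=0.$$
For $t=1$ the same holds on $\cX$ and $X$, with $\cO(D_1)$ the reflexive extension.
\end{proposition}

\begin{proof}
For $(l,m,n)=(\la_4,\mu_4,\nu_4)$, the second group is a summand of the first by the Cauchy formula. The complement of $Z$ in $\cX$ lies in the base loci of $h_A$ and $h_B$, so restriction to $Z$ is injective on $H^1$. We apply Proposition \ref{criterion} to sums of general members of the given systems.

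Each word contains one of $a_i,b_i,c_i$, so it is big. It has no stable fixed divisor, by Lemma \ref{systems}. Within each word the codimension two base loci are distinct and do not lie in $\delta$, and at most one of the smooth divisors $\De_{ij}^\circ$ occurs. This gives (a).

The table lists the degrees given by Lemma \ref{systems}(2). In class I the columns are labelled by $J$, and the three entries correspond to $A$, $B$, $C$ being the non-cyclic factor. In class III they correspond to $A$, $B$, $C$ being the cyclic factor.
{\footnotesize
$$
\begin{array}{c|c|c|c|c|c|c}
&\mathrm I,\ 123&\mathrm I,\ 124&\mathrm I,\ 134&\mathrm I,\ 234&\mathrm{II}&\mathrm{III}\\ \hline
D_0&001\ 101\ 011&001\ 101\ 011&111\ 100\ 000&111\ 000\ 100&100&1111\ 0111\ 1011\\
D_1&002\ 202\ 022&002\ 202\ 022&111\ 200\ 000&111\ 000\ 200&200&1111\ 0222\ 2022\\
D_2&003\ 002\ 002&003\ 002\ 002&111\ 100\ 100&111\ 100\ 100&300&0011\ 0022\ 0022\\
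D_3&000\ 200\ 011&001\ 201\ 011&001\ 201\ 011&001\ 001\ 111&000&2112\ 0112\ 2002\\
D_4&101\ 100\ 001&002\ 001\ 012&001\ 101\ 011&002\ 102\ 001&101&0002\ 0013\ 1003\\
D_5&000\ 101\ 010&000\ 100\ 011&000\ 110\ 001&000\ 010\ 101&000&1111\ 0101\ 1010\\
D_6&000\ 200\ 011&000\ 200\ 011&000\ 200\ 011&000\ 000\ 111&000&2111\ 0111\ 2000\\
D_7&011\ 010\ 012&101\ 100\ 102&001\ 101\ 012&010\ 110\ 021&120&0011\ 0022\ 1111\\
D_8&011\ 010\ 002&012\ 011\ 112&001\ 101\ 010&101\ 201\ 121&211&0111\ 0122\ 0202\\
D_9&103\ 102\ 102&002\ 001\ 002&110\ 210\ 211&000\ 100\ 101&301&1011\ 1022\ 1021\\
D_{10}&101\ 100\ 001&111\ 110\ 012&110\ 210\ 011&000\ 100\ 001&101&1111\ 0011\ 2110
\end{array}
$$}
Condition (b) holds in every row, and (c) holds in every row except $D_1$.
\end{proof}

\section{The kernel bundles}\label{kernels}

As usual in the study of syzygies (see \cite{Laz}), we need vanishing theorems for a kernel bundle and its squares. By conciseness, $\tau:V^*\ot W^*\to U$ is surjective on $\cM$. Let $\cK$ be its kernel.

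\begin{proposition}\label{K}
Let $\la,\mu,\nu$ be partitions.
\begin{enumerate}
\item If $\mu_4,\nu_4\ge1$, then $H^1(\cM,\cK\ot S_{\la\mu\nu})=0$.
\item If $\la_4,\mu_4,\nu_4\ge1$, then $H^1(\cM,S^2\cK\ot S_{\la\mu\nu})=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Restriction to $\cM^\circ$ is injective on $H^1$. In the chart \eqref{chart}, $\cK$ is the ideal generated by $s-t$ in $\cO[s,t]/(p(s),p(t))$. Evaluation at $(s_1,s_2)$ identifies it with the $(34)$-invariant summand of $\pi_*(b_1+c_2-\De_{12})$. Since $b_1+c_2-\De_{12}+h_B+h_C=D_0$, part (1) follows from Proposition \ref{eleven}.

A section of $S^2\cK$ has the form $(s-t)(s'-t')f(s,t,s',t')$, with $f$ symmetric in the two pairs. Evaluate it successively at $(s_i,s_j,s_k,s_l)$ for the six patterns $ijkl$ in the table below. A section with six zero values is zero. Suppose the earlier values vanish. Then the next one is divisible by the divisor in the second column. Indeed, besides the factor $\De_{ij}+\De_{kl}$, the function $f$ vanishes along each $\De_{ab}$ on which the pattern coincides with a relabelling of an earlier one. The value is also invariant under the group in the third column. Put $[k]=1+q+\dots+q^{k-1}$ and $g=[2][3][4]$.
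$$
\begin{array}{c|c|c|c|c}
ijkl&\text{divisor}&\text{group}&\text{generators}&\text{class}\\ \hline
1212&2\De_{12}&(34)&q^2g/[2]&D_1\\
1221&3\De_{12}&(12),(34)&q^4g/[2]^2&D_2+h_A\\
1213&\De_{12}+\De_{13}+\De_{23}&(23)&q^4g/[2]&D_3\\
1232&\De_{12}+\De_{13}+\De_{23}&(13)&q^4g/[2]&D_3'\\
1223&2\De_{12}+\De_{13}+2\De_{23}&1&q^5g&D_4\\
1234&\delta&(13)(24)&q^6(1+q^2)g/[2]^2&D_5
\end{array}
$$
The invariant polynomials divisible by the given divisor form a free graded module over $\BC[s_1,\dots,s_4]^{\FS_4}$. The fourth column counts its generators by degree. The sum of this column is
$$q^2(1+2q+6q^2+9q^3+14q^4+14q^5+14q^6+9q^7+6q^8+2q^9+q^{10}).$$
This equals $\frac12(\kappa(q)^2+\kappa(q^2))$, where $\kappa(q)=q[3][4]$ counts the generators of $\cK$. So all six evaluation maps are surjective.

Thus $S^2\cK(h_A+h_B+h_C)$ has a filtration on $\cM^\circ$ whose quotients are summands of direct images of line bundles. These line bundles are $b_i+c_j+b_k+c_l+\delta$ minus the listed divisor. By \eqref{classes} they are the classes in the last column, where $D_3'$ is $D_3$ with $B,C$ and $1,2$ exchanged.

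Take a class in $H^1(\cM,S^2\cK\ot S_{\la\mu\nu})$. The first evaluation map extends to all of $\cM$ by reflexivity, and it kills the class by Proposition \ref{eleven} for $D_1$. So on $\cM^\circ$ the class comes from the kernel of that map. The five remaining quotients have no $H^1$ on $\cM^\circ$, so the class is zero.
\end{proof}

For types with $\nu_4=0$ we use a smaller bundle. Let $\cU\subset\cZ_{3,3,3}^\circ$ be the open set where no $\bar w_i$ vanishes. Its complement has codimension three. Let $C'$ be the dual of the third copy of $\BC^3$. On $\cU$ the space $C'$ generates the module $W^*$, so $V^*\ot C'\to U$ is surjective. Let $\cG$ be its kernel.

\begin{proposition}\label{G}
If $l\ge1$ and $m\ge2$, then $H^1(\cU,\La2\cG(lh_A+mh_B))=0$.
\end{proposition}

\begin{proof}
We work on $\pi^{-1}\cU$, where line bundles have the same $H^1$ as on $\cX^\circ$, and we twist everything by $lh_A+mh_B$. Let $\Omega_i\subset C'$ be the rank two bundle of forms vanishing on $\bar w_i$. Then $\cG$ is a locally free $\cA$-module of rank two, with fiber $b_i\ot\Omega_i$ at the $i$-th character.

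The target of the surjection $\La2\cG\to\Lambda^2_{\cA}\cG$ is a summand of $\pi_*(2b_1-c_1)$. Its $H^1$ vanishes, because $2b_1-c_1+h_A+h_B=D_6$. The kernel is a summand of $\pi_*(b_{12}\ot\Omega_1\ot\Omega_2)$. To treat it, evaluate $\Omega_i$ at $\bar w_j$. This gives exact sequences
\begin{equation}\label{omega}
0\to\cO(-c_{ij})\to\Omega_i\to\cI_{ij}(c_j-\De_{ij})\to0,
\end{equation}
where $\cI_{ij}$ is the ideal of $F^C_{ij}$, which is smooth on $\pi^{-1}\cU$. Apply \eqref{omega} to $\Omega_1$ with $j=3$. Then apply it to $\Omega_2$, with $j=4$ on the quotient and $j=1$ on the subsheaf. If the ideals are omitted, the four resulting line bundles are, by \eqref{classes},
\begin{align*}
b_{12}+(c_3-\De_{13})+(c_4-\De_{24})&=D_7-h_A-h_B,\\
b_{12}+(c_3-\De_{13})-c_{24}&=D_8-h_A-h_B,\\
b_{12}-c_{13}+(c_1-\De_{12})&=D_9-h_A-h_B,\\
b_{12}-c_{13}-c_{12}&=D_{10}-h_A-2h_B.
\end{align*}
After the twist they have no $H^1$.

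It remains to justify omitting the ideals. For a bundle $L$, the map $H^1(\cI_{ij}L)\to H^1(L)$ is injective if $L$ has no sections on $F^C_{ij}$. At a general point of $F^C_{ij}$ we may scale so that $\bar w_i=\bar w_j$. Replace $u_i$ by $u_i+zu_j$ and $v_j$ by $v_j-zv_i$. This moves $W^*\subset U\ot V$, but fixes $U$, $V$ and the map $C'\to U\ot V$. At $z=\infty$ the two summands become a double point. We obtain complete rational curves covering a dense subset of $F^C_{ij}$.

On these curves $a_i$, $b_j$ and $\De_{ij}$ have degree one. The other $a_k,b_k,\De_{kl}$ are trivial, as are all $c_k$, all $\Omega_k$, $h_A$ and $h_B$. In the three cases $(i,j)=(1,3),(2,4),(2,1)$ used above, $b_{12}$ has degree zero and $L$ restricts to a sum of copies of $\cO(-1)$. So $L$ has no sections on $F^C_{ij}$.
\end{proof}

We also need one vanishing statement for $H^0$.

\begin{lemma}\label{hook}
If $\nu=(k,1,1,-1)$, then $N_{\la\mu\nu}=0$ for all $\la,\mu$.
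\end{lemma}

\begin{proof}
A general element of $W^*$ is an invertible slice. In the resulting chart $\Red$, the bundles $U,V$ are trivial and $W^*=\cO\oplus\mathfrak a$, where $\mathfrak a$ is the tautological bundle. A nonzero section of $S_{\la\mu\nu}$ has a nonzero component of top degree $k$ in a general slice. This gives a nonzero section of $S_{1,1,-1}\mathfrak a^*=S^2\mathfrak a\ot\det\mathfrak a^*$ on $\Red$.

At a Cartan subalgebra such a section is a quadratic form on $\mathfrak a^*$. For each root $\alpha$ there is a line in $\Red$ along which $\ker\alpha$ is fixed and the coroot moves. On this line $\mathfrak a=\cO^2\oplus\cO(-1)$, so the value of the form on $\alpha$ is a section of $\cO(-1)$ and vanishes. A quadratic form vanishing on all roots of $\mathfrak{sl}_4$ is zero.
\end{proof}

\section{Case of $\s_4(\BP^3\times\BP^2\times\BP^2)$}\label{case433}

Let $B'\subset B$ and $C'\subset C$ be spanned by the first three basis vectors, and put $S'=\Sym(A\ot B'\ot C')$. For integers $m,n$ define the $S'$-module
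$$N_{m,n}=\Gamma(\cZ_{4,3,3},mh_B+nh_C)=\bigoplus_{\la_4\ge0,\ \mu_4=m,\ \nu_4=n}N_{\la\mu\nu}\ot S_\la A\ot S_{\mu_1\mu_2\mu_3}B'\ot S_{\nu_1\nu_2\nu_3}C',$$
graded by $|\la|$. For $m,n\ge0$ it is an $S'$-submodule of $N$, and it contains all highest weight vectors with $\mu_4=m$ and $\nu_4=n$.

\begin{proposition}\label{modules}
\begin{enumerate}
\item $N_{0,0}$ is the quotient of $S'$ by the ideal generated by $M_6\cap S'$ and $M_9\cap S'$.
\item Every type in $\Tor_1(N_{1,0})$ has $|\la|\le5$, $\la=(2,2,1,1)$ or $\la=(2,2,2)$.
\item $N_{-1,0}$ and $N_{0,-1}$ are generated by types with $\la=(1,1,1,1)$, and $N_{-1,-1}$ by types with $\la=(2,2,2,2)$. All types in these three modules have $\mu_3,\nu_3\ge1$.
\item The submodule of $N_{1,-1}$ formed by the types with $\nu_3\ge1$ is generated by a type with $\la=(2,1,1)$.
\end{enumerate}
\end{proposition}

The generators in (1) were first obtained by computer in \cite{Oed}. Our model comes from Friedland's symmetrization conditions \cite{Fr}.

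\begin{proof}
Let $\BP^8=\BP\Hom(B'^*,C'^*)$. Let $Y$ be the scheme of pairs $([g],T)$ such that $gT\in A^*\ot C'^*\ot C'^*$ is symmetric. It is the zero scheme of a section of $A^*\ot\La2C'^*(1)$. Its fiber over $[g]$ has dimension $24$ if $g$ has rank at least two, and $28$ if $g$ has rank one. So $Y$ is a complete intersection of dimension $32$. It has a main component $Y_1$, and a component $Y_2$ over the rank one locus $\BP^2\times\BP^2$.

Near that locus, $Y$ is a smooth factor times $\{Qz=0\}$, where $Q$ is a generic $4\times4$ matrix and $z\in\BC^4$ consists of normal coordinates to $\BP^2\times\BP^2$. Hence $Y$ is reduced. The component $Y_1$ is locally a variety of complexes, so it is normal \cite{DS}. The intersection $D=Y_1\cap Y_2$ is the prime divisor $\det Q=0$ in $Y_2$. Since $\det Q$ is a section of $\det A^*\ot\cO(-2,2)$, we have exact sequences
$$0\to\cI\to\cO_Y\to\cO_{Y_1}\to0,\qquad0\to\cO_{Y_1}(-D)\to\cO_Y\to\cO_{Y_2}\to0,$$
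where $\cI=\det A\ot\cO_{Y_2}(2,-2)$.

We compare $Y_1$ with the open part of $\cZ_{4,3,3}$ where $U\to A^*$ is invertible. Both contain the dense orbit of the cone over $\s_4(\BP^3\times\BP^2\times\BP^2)$, with $g$ the projectivity taking each $[\bar v_i]$ to $[\bar w_i]$. The complement of this orbit in $Y_1$ has three divisors: the discriminant, the closure of the locus where $g$ has rank two, and $D$. In the stack it also has three: $\De$, the locus where three $\bar w_i$ are collinear, and the locus where three $\bar v_i$ are collinear. At a general point of each of the latter, $\BP T(A)$ meets the Segre variety in a finite scheme, so none of them is contracted. Hence the two spaces are isomorphic in codimension one. The last divisor corresponds to $D$, as $g$ has rank one there.

In codimension one, $g$ spans the kernel of the surjection from $\Hom(B'^*,C'^*)$ to the rank two $\cA$-module with fibers $b_i\ot C'^*/\bar w_i$. Taking determinants and using \eqref{classes},
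$$\cO(1)=\sum(2b_i+c_i)-2\delta=h_A-h_B,\qquad D=3\sum b_i-2\delta=h_A-2h_B+h_C.$$
Thus $N_{m,n}$ is the part with $\la_4\ge0$ of
$$(\det A)^{-m-n}\ot\Gamma\big(Y_1,\cO(-m-2n)(nD)\big).$$

We now apply \eqref{geom}. For $k\ge-1$, the nonzero Tor groups of $R\Gamma(Y,\cO(k))$ are
\begin{equation}\label{torY}
\La j(A\ot\La2C')\ot H^q(\BP^8,\cO(k-j))\subset\Tor_{j-q},\qquad q=0,\ j\le k\quad\text{or}\quad q=8,\ j\ge k+9.
\end{equation}
In particular there is no higher cohomology. For $Y_2$ we have $\xi=A\ot\cO(-1)\boxtimes\Omega$, where $\Omega\subset C'$ is tautological of rank two. So the Tor groups of $R\Gamma(Y_2,\cO(s,t))$ are
\begin{equation}\label{torY2}
S_{\kappa'}A\ot H^p(\cO(s-|\kappa|))\ot H^q(S_\kappa\Omega\ot\cO(t))\subset\Tor_{|\kappa|-p-q},\qquad4\ge\kappa_1\ge\kappa_2\ge0.
\end{equation}
Here $p=0$ if $|\kappa|\le s$, and $p=2$ if $|\kappa|\ge s+3$. Also $q=0$ if $\kappa_1\le t$, and $q=2$ if $\kappa_2\ge t+3$. Finally $q=1$ if $\kappa_2\le t+1<\kappa_1$, with $H^1=S_{\kappa_1-1,t+1,\kappa_2}C'$. In all other cases the term is zero.

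\smallskip
(1) For $(s,t)=(2,-2)$, the only term of \eqref{torY2} in homological degree at most zero is $\kappa=(1,1)$, in $\Tor_0$. So $\cI$ has no higher cohomology, and $\Gamma(\cI)$ is generated by one copy of the type $(3111,222,222)$. By \eqref{torY}, $N_{0,0}$ is a quotient of $S'$. Its ideal is generated by these sextics and by $\La9(A\ot\La2C')$, on which $SL(B')$ acts trivially. The types of minimal generators are symmetric in $B'$ and $C'$. So only the $SL(C')$-invariant summand is needed in degree nine, and this is $M_9\cap S'$.

\smallskip
(2) We twist by $(\det A)^{-1}$, so that degrees agree with those of $N_{1,0}$. For $(s,t)=(1,-3)$, formula \eqref{torY2} shows that $R\Gamma(\cI(-1))$ has a three-dimensional $\Tor_{-2}$ in degree $0$, a twelve-dimensional $\Tor_{-1}$ in degree $1$, and $\Tor_i$ in degree $i+4$ for $i\ge0$. So the torsion module $H^2(\cI(-1))$ is the cokernel of an equivariant $3\times12$ matrix of linear forms. This matrix must be the flattening. By the Buchsbaum--Rim complex, $\Tor_3$ of its cokernel lies in degree $5$. Hence $\Tor_0$ of the truncation $\tau_{\le1}R\Gamma(\cI(-1))$ lies in degrees at most $5$.

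Let $L$ be the part of $(\det A)^{-1}\ot\Gamma(Y,\cO(-1))$ with $\la_4\ge0$. Then $N_{1,0}$ is the cone of $\tau_{\le1}R\Gamma(\cI(-1))\to L$, so it remains to bound $\Tor_1(L)$. By \eqref{torY}, $L$ is resolved by the parts with $\la_4\ge0$ of free modules $F_i$ generated in degree $i+4$. The only generators of $F_0$ and $F_1$ with $\la_4<0$ have $\la=(2,2,1,-1)$ and $\la=(2,2,2,-1)$ respectively. By Lemma \ref{trunc}, they contribute only $(2,2,1,1)$ and $(2,2,2,0)$ to $\Tor_1(L)$. The other contributions have degree $5$.

\smallskip
(3) For $(s,t)=(3,-1)$ there are no terms in negative homological degree. So $\Gamma(Y_1,\cO(1))$ is a quotient of $\Gamma(Y,\cO(1))$, and is generated by the entries of $g$. In $N_{-1,0}$ these have $\la=(1,1,1,1)$, $\mu=(2,2,1,-1)$ and $\nu=(2,1,1)$. The case of $N_{0,-1}$ follows by symmetry.

The modules $\Gamma(Y,\cO(3))$ and $\Gamma(Y_2,\cO(3,3))$ are generated in degree zero. The second has $\Tor_1=H^0(\xi(3,3))$, which is irreducible, and the restriction map is nonzero on $\Tor_1$. So the kernel of restriction is generated by cubics in $g$. In $N_{-1,-1}$ these have $\la=(2,2,2,2)$ and $\mu=(4-\theta_3,4-\theta_2,4-\theta_1,-1)$ with $|\theta|=3$. Thus $\mu_3\ge1$, and $\nu_3\ge1$ by symmetry.

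\smallskip
(4) Let $F_\bullet$ be the minimal resolution of $\Gamma(Y_2,\cO(1,1))$. By \eqref{torY2}, its terms come from
$$F_0:\ \emptyset,\qquad F_1:\ (1),(3,1),(4),\qquad F_2:\ (3,2),(4,1),\qquad F_3:\ (4,2),\qquad F_4:\ (4,4).$$
The terms $\kappa=\emptyset,(1)$ form the presentation of $\Gamma(Y,\cO(1))$. So $N_{1,-1}$ is generated by two irreducible representations, $G_1$ and $G_2$. The first has $\la=(2,1,1)$ and $\nu=(2,2,1,-1)$. The second has $\la=(1,1,1,1)$ and $\nu=(3,2,0,-1)$. By Lemma \ref{trunc}, the part of $G_2\ot S'$ with $\nu_3\ge1$ is generated by one irreducible representation $G_3$, with $\la=\mu=(2,1,1,1)$ and $\nu=(3,2,1,-1)$.

The complex $F_\bullet$ has length four and resolves a module of codimension at least four, so its dual is acyclic. By minimality, $F_2$ has a nonzero component in $G_2\ot S'$. The summand $\kappa=(3,2)$ has $\la_4=0$ and cannot contribute. So the summand $\kappa=(4,1)$, which has the type of $G_3$, maps onto $G_3$. Thus the image of $G_3$ in $N_{1,-1}$ lies in the submodule generated by $G_1$.
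\end{proof}

\section{Case of $\s_4(\BP^3\times\BP^3\times\BP^3)$}\label{case444}

\subsection{The Koszul complex}
Put $\cR=\Sym(V\ot B)\ot\Sym(W\ot C)$, so that $N=\Gamma(\cM,\Sym(U\ot A)\ot\cR)$. Consider the composition
$$\phi:\ B\ot C\ot\cR\longrightarrow V^*\ot W^*\ot\cR\longrightarrow U\ot\cR$$
as a complex of $\cR$-modules in homological degrees $1$ and $0$. By the Cauchy formula, the Koszul complex $\La\bullet(A\ot B\ot C)\ot N$ equals $\bigoplus_\la S_\la A\ot\Gamma(S_\la\phi)$, where $S_\la\phi$ is the Schur complex \cite[\S2.4]{Weyman}. Its homology is $\Tor_\bullet(N)$.

The natural map
\begin{equation}\label{replace}
B^{\ot k}\ot\Sym(V\ot B)\longrightarrow V^{*\ot k}\ot\Sym(V\ot B)
\end{equation}
is injective. By Pieri's rule, its image in type $\mu$ consists of the summands of $V^{*\ot k}\ot S_\mu V$ with nonnegative last part. So it is an isomorphism when $\mu_4\ge k$. When $k=2$ and $\mu_4=1$, it misses only the summand $S_{\mu_1,\mu_2,\mu_3,-1}V$ of $S^2V^*\ot S_\mu V$.

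\begin{proposition}\label{normal}
$N=S/I$.
\end{proposition}

\begin{proof}
Consider a type of positive degree in $\Tor_0(N)$. After permuting the factors, either $\mu_4=\nu_4=0$ or $\mu_4,\nu_4\ge1$. The first case is excluded by Proposition \ref{modules}(1). In the second, \eqref{replace} and Proposition \ref{K}(1) show that $\phi\ot U^{\ot k}$ is surjective on sections of type $(\mu,\nu)$ for all $k$. So $H_0(\Gamma(S_\la\phi))$ vanishes in that type.
\end{proof}

Thus $\Tor_1(N)=I/S_+I$ is the space of minimal generators of $I$. Define two $S$-modules
$$H^+=H_1\,\Gamma(S^2\phi\ot\Sym(U\ot A)),\qquad H^-=H_1\,\Gamma(\La2\phi\ot\Sym(U\ot A)).$$

\begin{lemma}\label{strip}
Suppose $I$ has a minimal generator of type $(\la,\mu,\nu)$, and $\la/\la^-$ is a horizontal (resp.\ vertical) strip of two boxes. Then $H^+$ (resp.\ $H^-$) has a minimal generator of type $(\la^-,\mu,\nu)$.
\end{lemma}

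\begin{proof}
In the horizontal case, $S_\la\phi$ is a summand of $S^2\phi\ot S_{\la^-}\phi$. Filter the sections of this complex by the degree in the second factor. By Proposition \ref{normal}, applied to the multilinear part of $N$, the map $\phi\ot U^{\ot k}$ is surjective on sections for all $k$. So the row $H_0$ of the spectral sequence vanishes. The row $H_1$ is the part of type $\la^-$ of the Koszul complex of $H^+$. Hence the total $H_1$ is the part of type $\la^-$ of $\Tor_0(H^+)$. The vertical case is the same.
\end{proof}

\subsection{Small types}

\begin{lemma}\label{small}
Apart from $M_5$, the ideal $I$ has no minimal generators of the following types:
\begin{enumerate}
\item $\la=\mu$ is one of $(1,1,1,1)$, $(2,1,1,1)$, $(2,2,1,1)$;
\item $\la=\mu=(2,2,2,2)$ and $\nu_4=0$;
\item $\la=\mu=\nu=(k,1,1,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A general pencil of $4\times4$ matrices has rank four, so $I$ contains no type with $\nu_3=0$. The multiplicities in $S$ are given by $[1^4]^{\ot2}=[4]$ and
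\begin{align*}
[2111]^{\ot2}&=[5]+[41]+[32]+[311],\\
[2211]^{\ot2}&=[6]+[51]+2[42]+[411]+2[321]+[222]+[3111],\\
[2222]^{\ot2}&=[8]+[62]+[44]+[422]+[2222]+[5111]+[3311].
\end{align*}
This settles degrees four and five.

Next we exhibit some types in $N=S/I$. Write $T=\sum x_i\ot y_i\ot z_i$ and $d=\det(x_1,\dots,x_4)\det(y_1,\dots,y_4)$. Consider
$$d^2\prod_iq(z_i),\qquad d\sum_{i<j}(x_i\wedge x_j)\ot(y_i\wedge y_j)\,f(z_i,z_j;z_k,z_l),$$
where $q\in S^2C$, $f\in S^2(S^2C)\ot S^2C$ and $\{i,j,k,l\}=\{1,2,3,4\}$. In the chart \eqref{chart} we have $x_i=x(s_i)$, $y_i=y(s_i)$ and $z_i=z(s_i)/p'(s_i)$, with $x,y,z$ polynomial. Both expressions are regular, because $d$ is divisible by $\prod p'(s_i)$, and $\sum_ih(s_i)/p'(s_i)$ is regular for every polynomial $h$. The first gives the type $(2222,2222,422)$ in $N$, which proves (2). The second gives $(2211,2211,321)$ and $(2211,2211,222)$.

Now let $X,Y,Z,X'$ be the four $C$-slices of $T$. The entries of
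$$\Sigma(X;Y,Z)=Y\operatorname{adj}(X)Z-Z\operatorname{adj}(X)Y$$
lie in $M_5$ and have highest weight $(3,1,1)$ for $GL(C)$. Let $P\circ Q$ be the matrix of polarized $2\times2$ minors of $P$ and $Q$. The ideal generated by $M_5$ contains highest weight vectors for $GL(C)$ of types $(2211,2211,\nu)$ with $\nu=411$, $321$, $3111$. They have the respective forms
$$\Sigma\circ X,\qquad\Sigma\circ Y+\Sigma'\circ X,\qquad\sum_{\rm cyc}\Sigma(X;Y,Z)\circ X'+\Sigma''\circ X,$$
where $\Sigma',\Sigma''$ are combinations of polarizations of $\Sigma$, and the sum is over cyclic permutations of $Y,Z,X'$.

Take $X=\mathrm{Id}$. The first vector is nonzero whenever $[Y,Z]\ne0$. For the other two, take the entry in rows $3,4$ and columns $1,2$, which vanishes on every $P\circ\mathrm{Id}$. It is nonzero for the second vector at $Y=E_{31}+E_{42}$, $Z=E_{11}$. It is nonzero for the third at $Y=E_{31}$, $Z=E_{11}$, $X'=E_{42}$. Comparing multiplicities proves (1).

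With permanents in place of minors, the third vector gives a nonzero element of type $(3111,3111,3111)$ in the ideal generated by $M_5$. Multiplying its highest weight vector by powers of the highest weight variable gives the types in (3) for all $k\ge3$. These have multiplicity at most one in $S$, since a Kronecker coefficient of three hooks is at most one \cite{Remmel}. The cases $k\le2$ are contained in (1).
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(\la,\mu,\nu)$ be the type of a minimal generator of $I$. Up to permuting the factors, there are four cases.

\smallskip
{\it Case 1: $\mu_4=\nu_4=0$.} By Proposition \ref{modules}(1), the generator may be taken in $M_6$ or $M_9$.

\smallskip
{\it Case 2: $\la_4\ge1$, $\mu_4=1$, $\nu_4=0$.} Consider the polynomials in $\Sym(A\ot B\ot C')$ that are linear in the fourth $B$-slice, and invariant under adding the other $B$-slices to it. They form an $S'$-module generated by the $4\times4$ minors of the $B$-flattening. This module maps onto $N_{1,0}$, and the kernel contains the highest weight vector of our generator. By Proposition \ref{modules}(2), either $|\la|\le5$ or $\la=(2,2,1,1)$. In particular $\la_4=1$, so the same argument applies to $\mu$. Hence $\la=\mu$, and by Lemma \ref{small}(1) the generator lies in $M_5$.

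\smallskip
{\it Case 3: $\la_4,\mu_4\ge2$, $\nu_4=0$.} We may replace $C$ by $C'$. By Lemma \ref{small}(2) and symmetry, we may assume $\la_1\ge3$. Then we can remove a horizontal strip of two boxes so that $\la^-_4\ge1$. Since $\mu_4\ge2$, \eqref{replace} identifies the part of $H^+$ of type $(\la^-,\mu)$ with a summand of the middle homology of the sections of
$$\La2(V^*\ot C')\to V^*\ot C'\ot U\to S^2U$$
on $\cU$, twisted by $\la^-_4h_A+\mu_4h_B$. This complex is a resolution of $\La2\cG$. So the homology vanishes by Proposition \ref{G}, contradicting Lemma \ref{strip}.

\smallskip
{\it Case 4: $\la_4,\mu_4,\nu_4\ge1$.} By Lemma \ref{small}(3), the three partitions are not all hooks. Call a partition {\it safe} if it is a hook or its fourth part is at least two. We can order the factors so that $\la$ is not a hook, and either $\mu,\nu$ are both safe or $\mu_4=\nu_4=1$. Indeed, if at most one partition is unsafe, put it first, and if none is, put any non-hook first. Otherwise, put first a non-hook whose fourth part is maximal.

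Remove a vertical strip of two boxes from $\la$. If $\la_4\ge2$, take it from rows three and four. If $\la_4=1$, take it outside the first column, which is possible because $\la_2\ge2$. In both cases $\la_4^-\ge1$. Compare $\La2\phi$ with the resolution
$$S^2(V^*\ot W^*)\to V^*\ot W^*\ot U\to\La2U$$
of $S^2\cK$. By \eqref{replace}, in type $(\la^-,\mu,\nu)$ they have the same sections in homological degrees $0$ and $1$. By Proposition \ref{K}(2), every class in $H^-$ of this type is therefore the image of a section $z$ of $S^2(V^*\ot W^*)\ot S_{\la^-\mu\nu}$.

Write $z=z_0+z_B+z_C+z_{BC}$, where the subscript records the factors in which the last part is $-1$. The term $z_0$ comes from $\La2\phi$, so it gives zero in $H^-$. If $\mu$ and $\nu$ are safe, the other terms vanish by \eqref{replace} and Lemma \ref{hook}. This contradicts Lemma \ref{strip}.

So let $\mu_4=\nu_4=1$, and take $z$ to be a highest weight vector. Wedging with the image of $C'$ defines a map $W^*\to\cO(-h_C)$. Its square $S^2W^*(h_C)\to\cO(-h_C)$ identifies the cokernel of \eqref{replace} with the part of $\cO(-h_C)$ where $\nu_3\ge1$. Let $N^C$ be the part of $\Gamma(\cZ_{4,4,3},-h_C)$ where $\nu_3\ge1$. Then $z_C$ is an element of $S^2B\ot N^C$, and taking its class defines a map $S^2B\ot N^C\to H^-$ that is linear over $\Sym(A\ot B\ot C')$. Only generators of $N^C$ whose $B$-partition has fourth part at most one can contribute to our type. These are among the generators of $N_{0,-1}$ and of the submodule in Proposition \ref{modules}(4). The same holds for $z_B$ by symmetry. Modulo these contributions, the class of $z_{BC}$ depends $S'$-linearly on an element of $N_{-1,-1}$.

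By Proposition \ref{modules}(3) and (4), a minimal generator of $H^-$ of our type must therefore have
$$\la^-=(2,1,1),\quad(1,1,1,1)\quad\text{or}\quad(2,2,2,2).$$
The first is excluded because $\la_4^-\ge1$. The last is excluded because, when $\la_4\ge2$, our choice gives $\la_2^->\la_3^-$. So $\la=(2,2,1,1)$. Since $\mu$ and $\nu$ are not both safe, one of them is also $(2,2,1,1)$. This contradicts Lemma \ref{small}(1).

\smallskip
Thus $M_5$, $M_6$ and $M_9$ generate $I$. Every type in the ideal generated by $M_5$ has at least two partitions with four parts, and every type in the ideal generated by $M_6$ has at least one. So none of the generators is redundant. Their numbers are $3\cdot4\cdot4\cdot36$, $3\cdot10^3$ and $20^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
When all dimensions are at least four, the ideal is generated by the $5\times5$ minors of the flattenings and the modules inherited from the basic case \cite[Theorem 3.1 and Proposition 5.1]{LW}. Restriction to smaller spaces maps the ideal onto the ideal, which gives the remaining cases.
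\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} E. Allman and J. Rhodes, {\it Phylogenetic ideals and varieties for the general Markov model}, Adv. in Appl. Math. 40 (2008), 127--148.

\bibitem{BO} D. Bates and L. Oeding, {\it Toward a salmon conjecture}, Exp. Math. 20 (2011), 358--370.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem{BI} P. B\"urgisser and C. Ikenmeyer, {\it Geometric complexity theory and tensor rank}, arXiv:1011.1350.

\bibitem{DH} N. Daleo and J. Hauenstein, {\it Numerically deciding the arithmetically Cohen--Macaulayness of a projective scheme}, J. Symbolic Comput. 72 (2016), 128--146.

\bibitem{DS} C. De Concini and E. Strickland, {\it On the variety of complexes}, Adv. Math. 41 (1981), 57--77.

\bibitem{Fr} S. Friedland, {\it On tensors of border rank $l$ in $\BC^{m\times n\times l}$}, Linear Algebra Appl. 438 (2013), 713--737.

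\bibitem{FG} S. Friedland and E. Gross, {\it A proof of the set-theoretic version of the salmon conjecture}, J. Algebra 356 (2012), 374--379.

\bibitem{IM} A. Iliev and L. Manivel, {\it Varieties of reductions for $\mathfrak{gl}_n$}, arXiv:math/0501329.

\bibitem{JJ1} J. Jagie\l\l a and J. Jelisiejew, {\it Classification and degenerations of small minimal border rank tensors via modules}, arXiv:2409.06025.

\bibitem{JJ2} J. Jagie\l\l a and J. Jelisiejew, {\it Unrestrictions and concise secant varieties}, arXiv:2604.24879.

\bibitem{KM} J. Koll\'ar and S. Mori, {\it Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{LM1} J.M. Landsberg and L. Manivel, {\it On the ideals of secant varieties of Segre varieties}, Found. Comput. Math. 4 (2004), 397--422.

\bibitem{LM2} J.M. Landsberg and L. Manivel, {\it Generalizations of Strassen's equations for secant varieties of Segre varieties}, Comm. Algebra 36 (2008), 405--422.

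\bibitem{LW} J.M. Landsberg and J. Weyman, {\it On the ideals and singularities of secant varieties of Segre varieties}, Bull. Lond. Math. Soc. 39 (2007), 685--697.

\bibitem{Laz} R. Lazarsfeld, {\it A sampling of vector bundle techniques in the study of linear series}, in Lectures on Riemann surfaces, World Scientific, 1989, 500--559.

\bibitem{Oed} L. Oeding, {\it Are all secant varieties of Segre products arithmetically Cohen--Macaulay?}, arXiv:1603.08980.

\bibitem{Raicu} C. Raicu, {\it Secant varieties of Segre--Veronese varieties}, Algebra Number Theory 6 (2012), 1817--1868.

\bibitem{Remmel} J. Remmel, {\it A formula for the Kronecker products of Schur functions of hook shapes}, J. Algebra 120 (1989), 100--118.

\bibitem{Strassen} V. Strassen, {\it Rank and optimal computation of generic tensors}, Linear Algebra Appl. 52/53 (1983), 645--685.

\bibitem{Weyman} J. Weyman, {\it Cohomology of vector bundles and syzygies}, Cambridge University Press, 2003.

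\end{thebibliography}

\end{document}
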